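# Unsplittable flow on trees: an O((log log n)²)-approximation, and no constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonsma, Schulz and Wiese gave a constant-factor approximation for unsplittable flow on a path and asked whether one exists on trees. We extend their theorem to all trees with ratio $O((\log\log\lambda)^2)$, where $\lambda$ is the number of leaves. For $n$ tasks this is $O((\log\log n)^2)$; the best previous ratio was $O(\log^2 n)$. The same bound in $n$ holds for monotone submodular objectives. On paths we obtain $O(\log\log n)$ for submodular objectives and for bag constraints, improving $O(\log n)$ and $O(\log n/\log\log n)$ respectively. Finally, we answer the question negatively: no constant ratio is possible on trees unless P = NP.

## 1. Introduction

An instance of *unsplittable flow on a tree* consists of a tree $T=(V,E)$ with positive integer capacities $u_e$, and $n$ tasks. Task $i$ has a path $P_i$ with at least one edge, a positive integer demand $d_i$, and a profit $w_i\ge0$. A set of tasks is *feasible* if its total demand on every edge $e$ is at most $u_e$. We seek a feasible set of maximum profit. We do not make the no-bottleneck assumption $\max_i d_i\le\min_e u_e$.

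### Previous results

**Paths.** Bonsma, Schulz and Wiese [4] gave a polynomial-time $(7+\varepsilon)$-approximation. The ratio was improved to $2+\varepsilon$ [2], and eventually to a PTAS by Grandoni, Mömke and Wiese [15]. So the ratio for linear profits on a path is settled. What remained open is how far the theorem of [4] extends to other networks and objectives.

**Trees.** Chekuri, Ene and Korula [8] gave an $O(\log^2n)$-approximation, and $O(\log n)$ for unit profits. Friggstad and Gao [12] matched the first bound with a linear program. A constant ratio is known under the no-bottleneck assumption [9], and the problem is APX-hard [13]. Whether a constant ratio is possible in general was asked in [4].

**Other objectives.** Adamaszek, Chalermsook, Ene and Wiese [1] gave an $O(k\log n)$-approximation for submodular objectives on trees of pathwidth $k$. This is $O(\log n)$ on paths and $O(\log^2n)$ in general. With *bag constraints*, the tasks are partitioned into bags and at most one task per bag may be chosen. On paths, the best ratio for this problem was $O(\log n/\log\log n)$, due to Grandoni, Ingala and Uniyal [14]; see also [3].

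To my knowledge, these are the best previous bounds.

### New results

Logarithms are base 2, and $\operatorname{llog}t=\log\log\max\{t,16\}$. Our algorithms are randomized and run in polynomial time. Their guarantees hold in expectation.

**Theorem 1.** *Unsplittable flow on trees with $\lambda$ leaves has an $O((\operatorname{llog}\lambda)^2)$-approximation. In particular, it has an $O((\log\log n)^2)$-approximation on all trees.*

**Theorem 2.** *For a monotone submodular objective $\varphi$ with $\varphi(\emptyset)=0$, given by a value oracle, there is an $O(\operatorname{llog}n+(\operatorname{llog}\lambda)^2)$-approximation. This is $O(\log\log n)$ on paths and $O((\log\log n)^2)$ on all trees. The same bounds hold for linear profits with bag constraints.*

**Theorem 3.** *For every constant $\alpha$, it is NP-hard to approximate unsplittable flow on trees within a factor $\alpha$. This holds for linear profits and polynomially bounded demands and capacities.*

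The algorithm rounds a new linear program (Section 2). Certain *sparse* sets of tasks can be rounded with constant loss (Section 3). Removing four sparse sets reduces the fractional number of tasks per edge from $g$ to $O(\sqrt g\log n)$ (Section 4). After $O(\log\log n)$ repetitions $g$ is polylogarithmic, and the remaining tasks can be handled with loss $O(\log^2g)$ (Section 5). Section 7 proves Theorem 3 and can be read independently.

**Conventions for the algorithm.** Discard tasks that are infeasible on their own. Restrict $T$ to the smallest subtree containing all tasks, so that $\lambda\le2n$. Replace each vertex of degree above three by a tree of maximum degree three whose edges have capacity $\sum_i d_i$. This can be done without changing $\lambda$ or the feasible sets, so we assume that all degrees are at most three. When $T$ is rooted, the *top* of a task is its vertex nearest the root.

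## 2. The relaxation

An edge $e$ is *tight* for task $j$ if $e\in P_j$ and $d_j>u_e/2$. No edge is tight for two tasks of a feasible set.

If $j$ is selected, the other tasks on a tight edge $e$ must fit into $u_e-d_j$. The relaxation certifies this by a fractional cut of small capacity, made of edges of capacity below $u_e$. Its variables are:

- $x_j\in[0,1]$ for each task $j$;
- $z_{j,e,f}\ge0$ for each task $j$, each tight edge $e$ of $j$, and each edge $f$ with $u_f<u_e$;
- $c_{j,P}\ge0$ for each task $j$ and each path $P$ of $T$.

Write $z_{j,e}(P)=\sum_{f\in P}z_{j,e,f}$, where missing variables are zero. The constraints are

$$\sum_{i:\,e\in P_i}d_ix_i\le u_e\qquad\text{for every edge } e,\tag{1}$$

$$\sum_f u_fz_{j,e,f}\le\tfrac12(u_e-d_j)x_j\qquad\text{for } e \text{ tight for } j,\tag{2}$$

$$c_{j,P}+z_{j,e}(P)\ge x_j\qquad\text{for } e\in P \text{ tight for } j,\tag{3}$$

$$\sum_{j:\,v\in P_j}c_{j,P}\le16\qquad\text{for every vertex } v \text{ and path } P.\tag{4}$$

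This program has polynomial size.

**Lemma 4.** *The indicator vector of every feasible set $S$ extends to a solution of (1)–(4).*

*Proof.* Set all variables of tasks outside $S$ to zero. Let $e$ be tight for $j\in S$. For each other task $i\in S$ using $e$, and on each side of $e$, take the tight edge of $i$ nearest to $e$, if there is one. Let $Z(j,e)$ be the set of edges taken.

An edge $f$ taken for $i$ satisfies $u_f<2d_i\le2(u_e-d_j)<u_e$. Each task contributes at most two edges, so $\sum_{f\in Z(j,e)}u_f\le4(u_e-d_j)$. Setting $z_{j,e,f}=1/8$ on $Z(j,e)$, and zero elsewhere, gives (2).

Set $c_{j,P}=1$ if $j$ has a tight edge $e\in P$ with $|P\cap Z(j,e)|<8$, and $c_{j,P}=0$ otherwise. This gives (3).

For (4), split $P$ at its vertex nearest to $v$, and let $P'$ be one of the two parts. Let $j_1,j_2,\dots$ be the tasks of $S$ that contain $v$ and have a tight edge on $P'$. Let $e_t$ be the tight edge of $j_t$ on $P'$ farthest from $v$. These edges are distinct, and we number the tasks by decreasing distance of $e_t$ from $v$.

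Let $e$ be any tight edge of $j_t$ on $P'$. For $s<t$, task $j_s$ contains $v$ and $e_s$, so it uses $e$. It therefore contributes an edge of $P'$ to $Z(j_t,e)$. These $t-1$ edges are tight for different tasks, so they are distinct. Hence only $j_1,\dots,j_8$ can have $c_{j,P}=1$ because of an edge of $P'$. The two parts together give (4). ∎

From now on, fix a solution of (1)–(4) and delete the tasks with $x_i=0$. The *mass* of a set $A$ of tasks is $x(A)=\sum_{i\in A}x_i$. Its *congestion* is the largest mass of its tasks using a single edge.

Task $j$ *blocks* a path $P$ *at* $e$ if $e\in P$ is tight for $j$ and $z_{j,e}(P)<x_j/2$. It *blocks* $P$ if it does so at some edge. In that case $c_{j,P}>x_j/2$ by (3). Constraint (4) and the nonnegativity of $z$ give:

**(B1)** For every vertex $v$ and path $P$, the tasks that contain $v$ and block $P$ have mass at most 32.

**(B2)** If $j$ blocks $P$ at $e$, it blocks every subpath of $P$ containing $e$.

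Call a set $S$ *safe* if, for every $j\in S$ and every tight edge $e$ of $j$, at least one of the following holds:

- $S$ does not overload $e$;
- $j$ does not block $P_i$ at $e$ for any $i\in S\setminus\{j\}$.

**Lemma 5.** *Suppose that $S$ is safe and that every edge overloaded by $S$ is tight for some task of $S$. Then $S$ is feasible.*

*Proof.* Otherwise, take an overloaded edge $e$ of minimum capacity. It is tight for some $j\in S$. Let $S'$ be the set of other tasks of $S$ using $e$. By safety, $z_{j,e}(P_i)\ge x_j/2$ for all $i\in S'$. No edge $f$ with $u_f<u_e$ is overloaded, so

$$\frac{x_j}2\sum_{i\in S'}d_i\le\sum_{i\in S'}d_i\,z_{j,e}(P_i)\le\sum_fu_fz_{j,e,f}\le\frac{x_j}2(u_e-d_j).$$

Thus $e$ is not overloaded, a contradiction. ∎

## 3. Rounding sparse sets

Let $K$ be a sufficiently large absolute constant. A set of tasks is *sparse* if it comes with a loopless digraph in which

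- every out-neighbourhood has mass at most $K$, and
- every independent set is safe.

Let $\Phi(x)$ be the expected value of $\varphi$ on a random set containing each task $i$ independently with probability $x_i$. For linear profits, $\Phi(x)=\sum_iw_ix_i$. The next lemma uses grouping by demand, as in [9], and the contention resolution method of [10].

**Lemma 6.** *Suppose we can sample a sparse set $A$ with $\Pr[i\in A]\ge1/\alpha$ for every task $i$. Then we can sample a feasible set $S$ with $\mathbb E\,\varphi(S)=\Omega(\Phi(x)/\alpha)$.*

*Proof.* The *scale* of task $i$ is $\lfloor\log d_i\rfloor$. Let $X_{k,e}$ be the mass of the scale-$k$ tasks using $e$, and put
$$m_{k,e}=\lfloor1+X_{k,e}/8\rfloor.$$
Root $T$ and order the tasks by nondecreasing depth of their tops.

Independently sample $A$, a uniform $r\in\{0,1,2\}$, and a set $J$ containing each task $i$ independently with probability $\eta x_i$. Here $\eta>0$ is a small constant. Put a task $i\in A\cap J$ of scale $k\equiv r\pmod3$ into $S$ if both of the following hold:

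(a) no out-neighbour of $i$ belongs to $J$;

(b) every $e\in P_i$ is used by fewer than $m_{k,e}$ earlier scale-$k$ tasks of $J$.

*Feasibility.* By (a), $S$ is safe. By (b), at most $m_{k,e}$ scale-$k$ tasks of $S$ use $e$. Suppose that $e$ is used by $S$ but is tight for no task of $S$. Let $d\le u_e/2$ be the largest demand of a task of $S$ on $e$. Choose one such task from each scale present. Their total demand is at most
$$d+\frac d4\left(1+\frac18+\frac1{64}+\cdots\right)\le\frac9{14}u_e.$$
By (1), the others have total demand at most $\sum_k2^{k+1}X_{k,e}/8\le u_e/4$. So $e$ is not overloaded, and Lemma 5 applies.

*Survival.* Condition on $A$, on $r$, and on $i\in J$, where $i\in A$ has scale $k\equiv r$. Test (a) fails with probability at most $\eta K$.

For (b), consider either of the at most two downward parts of $P_i$ starting at its top. An earlier task that uses an edge of this part also uses all higher edges of the part. So for each integer $m\ge1$, only the highest edge with $m_{k,e}=m$ needs to be tested. Since $X_{k,e}\le8m$, that test fails with probability at most $(8\eta m)^m/m!\le(24\eta)^m$. For small $\eta$, the total failure probability is at most
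$$\eta K+2\sum_{m\ge1}(24\eta)^m\le\tfrac12.$$

*Value.* Let $D_i=\varphi(J_{<i}\cup\{i\})-\varphi(J_{<i})$, where $J_{<i}$ is the set of tasks of $J$ earlier than $i$. Then $\varphi(J)=\sum_{i\in J}D_i$, and submodularity gives $\varphi(S)\ge\sum_{i\in S}D_i$.

Under the conditioning above, $D_i$ and the indicator of $i\in S$ are both nonincreasing functions of $J\setminus\{i\}$. By Harris's inequality they are nonnegatively correlated. Therefore
$$\mathbb E\,\varphi(S)\ge\frac{\mathbb E\,\varphi(J)}{6\alpha}=\frac{\Phi(\eta x)}{6\alpha}\ge\frac{\eta\,\Phi(x)}{6\alpha}.$$
The last step uses the concavity of $\Phi$ along nonnegative directions [6]. ∎

## 4. Reducing congestion

A *cluster* is a subtree $R$ with at least one edge, together with at most two designated vertices called *ports*. Every vertex of $R$ incident with an edge outside $R$ must be a port. The other vertices of $R$ are *interior*. If there are two ports, the path between them is the *spine*.

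A path *ends in* $R$ if one of its ends is interior to $R$. A path that shares an edge with $R$ but does not end in $R$ meets $R$ exactly in its spine.

To *split* $R$ at a vertex set $U$, proceed as follows.

1. Add the ports of $R$ to $U$.
2. Add all degree-three vertices of the smallest subtree spanning these vertices. Call the resulting set $U^+$.
3. Cut $R$ at every vertex of $U^+$. The edge-disjoint pieces are the *children* of $R$. The ports of a child are its vertices in $U^+$.

Both $|U^+|$ and the number of children are $O(|U|+1)$. The ports of a child are leaves of that child. There are at most two, since the median of three would belong to $U^+$ without being a leaf of the child. Hence children are clusters. The interior of a child lies in the interior of $R$ and within one component of $R-U$.

A task is *internal* to $R$ if all its vertices are interior to $R$. Such a task is either internal to a child or contains a vertex of $U^+$. In the latter case, $R$ is its *home*. A task with home $R$ contains a port of every child in which it has an edge.

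Call a task with home $R$ *special* if it blocks the spine of a child of $R$, and *ordinary* otherwise.

**Lemma 7.** *Consider the tasks with home $R$.*

1. *The special ones have mass $O(|U|+1)$.*
2. *For any path $P$, the ordinary ones that block $P$ have mass at most 128. There are none unless $P$ ends in $R$.*
3. *The ordinary ones form a sparse set.*

*Proof.* A task with home $R$ that blocks the spine of a child contains one of that child's two ports. By (B1), each child accounts for special mass at most 64. This proves (1).

Suppose that an ordinary task blocks $P$ at an edge of a child $R'$. By (B2), it blocks $P\cap R'$. So $P\cap R'$ is not the spine of $R'$, and $P$ ends in $R'$, hence also in $R$. There are at most two such children, with at most four ports in total. Now (B1) gives (2).

For (3), draw an arc from $i$ to $j\ne i$ whenever $j$ blocks $P_i$. ∎

**Lemma 8.** *There is an absolute constant $C\ge1$ with the following property. Let $A$ have mass at most $X$ and congestion at most $g$, where $X\ge16$ and $g\ge4$. In polynomial time, $A$ can be partitioned into four sparse sets and a set of congestion at most $C\sqrt g\log X$.*

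*Proof.* Consider only tasks of $A$, and put $h=\lceil\sqrt g\rceil\ge2$.

*The hierarchy.* Start with the cluster $T$, without ports, at level zero. Leave a cluster $R$ unsplit if its internal tasks have mass at most one. Otherwise, define two weightings of its vertices.

- In the first, each task $i$ internal to $R$ places weight $x_i$ on one of its ends.
- In the second, each task $i$ whose home is an ancestor $a\ge1$ levels above $R$ places weight $x_i(h/2)^a$ on each of its ends interior to $R$. Let $\Gamma(R)$ be the total of this weighting.

For any nonnegative vertex weighting of a tree, one can delete at most $h$ vertices so that each component has at most a $1/h$ fraction of the weight. To do so, repeatedly select a deepest vertex whose remaining subtree exceeds that fraction, and discard that subtree. Let $U$ be the union of such sets for the two weightings. Split $R$ at $U$ and recurse.

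Internal mass drops by a factor of at least $h$ at each level, so there are $O(\log X)$ levels.

Every task with home $R$ uses an edge incident with $U^+$. These tasks therefore have mass $O(gh)$. For a child $R'$ we obtain
$$\Gamma(R')\le\frac h2\left(\frac{\Gamma(R)}h+O(gh)\right)\le\frac{\Gamma(R)}2+O(h^4).$$
Since $\Gamma(T)=0$, every cluster has $\Gamma(R)=O(h^4)$. Dividing by $(h/2)^4$ gives:

$(*)$ *The tasks that end in $R$ and whose home is at least four levels above $R$ have mass $O(1)$.*

*The remainder.* This consists of all special tasks and all tasks internal to unsplit clusters. An edge lies in at most one cluster per level and in exactly one unsplit cluster. By Lemma 7(1), the remainder has congestion $O(h\log X)$.

*The sparse sets.* Partition the ordinary tasks by the level of their home modulo four. Within one part, draw arcs from a task $j$ with home $R$ to every other task that

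(i) has home $R$ and blocks $P_j$; or

(ii) has its home at a proper ancestor of $R$ and ends in $R$; or

(iii) contains a port of $R$ and blocks $P_j$.

These sets have mass $O(1)$, by Lemma 7(2), $(*)$ and (B1) respectively.

Let $i,j$ be nonadjacent tasks of this part that share an edge. We show that neither blocks the path of the other, which proves that independent sets are safe. If their homes coincide, this follows from (i).

Otherwise, we may assume that the home of $i$ is a proper ancestor of the home $R$ of $j$. By (ii), $P_i$ does not end in $R$. So $j$ does not block $P_i$, by Lemma 7(2). Also, $P_i$ meets $R$ in its spine and hence contains a port. By (iii), $i$ does not block $P_j$. ∎

## 5. Sets of low congestion

We first handle the edges of one path, using the rectangles of [4]. The distinction between corner intersections and crossings is standard; see, for example, [7].

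**Lemma 9.** *Let $Q$ be a path of $T$. Let $B$ be a set of tasks of congestion at most $g$, where $g\ge4$, each having a tight edge on $Q$. Then $B$ can be partitioned into classes $1,\dots,\lceil\log g\rceil$, each with a digraph whose out-neighbourhoods have mass at most 192 and whose independent sets overload no edge of $Q$.*

*Proof.* For $i\in B$, let $I_i$ be the set of edges of $P_i\cap Q$. Let $p_i\in I_i$ have minimum capacity $b_i$. This edge is tight for $i$. Associate with $i$ the discrete rectangle $I_i\times Y_i$, where
$$Y_i=\{b_i-d_i+1,\dots,b_i\}.$$
Tasks with disjoint rectangles do not overload any $e\in Q$: those using $e$ have disjoint sets $Y_i\subseteq\{1,\dots,u_e\}$ with $|Y_i|=d_i$.

We claim that the rectangles containing any cell $(e,y)$ have mass at most 32. Suppose there is such a rectangle, and let $P$ be the maximal subpath of $Q$ containing $e$ whose capacities are all at least $y$. If the rectangle of $i$ contains the cell, then $p_i\in P$ and $b_i-d_i<y$. By (2),
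$$z_{i,p_i}(P)\le\frac{(b_i-d_i)x_i}{2y}<\frac{x_i}2.$$
So $i$ blocks $P$. Applying (B1) at an end of $e$ proves the claim.

Write $i\preceq j$ if $I_j\subseteq I_i$ and $Y_i\subseteq Y_j$. This relation is transitive. Put $\Delta(j)=x(\{i\in B:i\preceq j\})$, so that $\Delta(j)\le g$. The class of $j$ is the least integer $t\ge1$ with $\Delta(j)\le2^t$.

If $k\preceq i\preceq j$, the rectangle of $i$ contains $I_j\times Y_k$. By the claim,
$$\sum_{i\preceq j}x_i\Delta(i)=\sum_{k\preceq j}x_k\,x(\{i:k\preceq i\preceq j\})\le32\Delta(j).$$
Hence the tasks $i\preceq j$ in the class of $j$ have mass at most 64. For $t\ge2$ this follows from $\Delta(i)>2^{t-1}$, and for $t=1$ from $\Delta(j)\le2$.

Within a class, draw an arc from $j$ to $i\ne j$ if $i\preceq j$, or if the rectangle of $i$ contains a corner cell of the rectangle of $j$. Each out-neighbourhood has mass at most $64+4\cdot32=192$.

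Suppose two rectangles intersect and neither contains a corner of the other. Then $I_j\subsetneq I_i$ or $Y_j\subsetneq Y_i$, and the same holds with $i$ and $j$ exchanged. This forces $i\preceq j$ or $j\preceq i$. So independent sets have pairwise disjoint rectangles. ∎

**Lemma 10.** *Let $A$ have congestion at most $g$, where $g\ge4$. We can sample a sparse subset containing each task of $A$ with probability $\Omega(1/\log^2g)$. If all tasks of $A$ lie on one path, the probability is $\Omega(1/\log g)$.*

*Proof.* For a path, use Lemma 9 and add a class 0, without arcs, for the tasks with no tight edge. Every class is sparse. Choose one uniformly.

*Tracks.* In the general case, root $T$ at a leaf. Working downwards, we declare one child edge of each vertex *heavy* and the other, if present, *light*. For $e\in P_i$, let $k_i(e)$ count the light edges from the top of $i$ down to $e$, including $e$. Put
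$$\Psi(e)=\sum_{i\in A:\,e\in P_i}x_i\left((3/2)^{k_i(e)}-1\right).$$

The edge at the root is heavy and has $\Psi=0$. At a vertex with parent edge $e$, let $\psi_f$ be the contribution to $\Psi(e)$ of the tasks that continue into the child edge $f$. Declare a child edge with the largest $\psi_f$ heavy. If $f$ is heavy, then $\Psi(f)=\psi_f\le\Psi(e)$. If $f$ is light, then
$$\Psi(f)\le\tfrac32\psi_f+\tfrac g2\le\tfrac34\Psi(e)+\tfrac g2.$$
Thus $\Psi\le2g$ everywhere. Put $L=\lceil\log_{3/2}(2g+1)\rceil$. On each edge $e$, the tasks with $k_i(e)>L$ have mass at most one.

The heavy edges partition $V$ into downward paths, possibly single vertices, which we call *tracks*. Let $Q(i)$ be the track containing the top of $i$. For a track $Q$ not containing the root, let $e_Q$ be the light edge just above it.

*Sampling.* Activate each track independently with probability $1/(4L)$. Call $i$ *eligible* if $Q(i)$ is active and every track $Q$ with $e_Q\in P_i$ and $k_i(e_Q)\le L$ is inactive. There are at most $2L$ tracks of the latter kind, and none is $Q(i)$. So $i$ is eligible with probability at least $1/(8L)$.

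For each track $Q$, apply Lemma 9 to the tasks with $Q(i)=Q$ that have a tight edge on $Q$. Give the other tasks with $Q(i)=Q$ class 0. Choose $t\in\{0,\dots,\lceil\log g\rceil\}$ uniformly, and return all eligible tasks of class $t$. Each task is returned with probability $\Omega(1/\log^2g)$.

*Sparseness.* From a returned task $j$ with $Q(j)=Q$, draw arcs to the following other returned tasks:

(i) tasks $i$ with $e_Q\in P_i$ and $k_i(e_Q)>L$;

(ii) tasks that block $P_j$ and contain an end of $P_j\cap Q$, which may be a single vertex;

(iii) its out-neighbours from Lemma 9, if $t\ge1$.

Their total mass is at most $1+64+192$.

Let $S$ be independent, and suppose that $i,j\in S$ share an edge. We may assume that the top of $i$ is an ancestor of the top of $j$. If $Q(i)\ne Q(j)$, then $P_i$ contains $e_{Q(j)}$. Since $Q(j)$ is active and $i$ is eligible, we get $k_i(e_{Q(j)})>L$, contradicting (i). So tasks of $S$ that share an edge have the same track.

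Now let $e$ be tight for $j\in S$, and put $Q=Q(j)$. If $e\in Q$, then $t\ge1$ and $e$ is not overloaded, by Lemma 9. Otherwise, let $v$ be the vertex of $Q$ nearest to $e$. Task $j$ contains $v$, and $v$ is an end of $P_i\cap Q$ for every other $i\in S$ using $e$. By (ii), $j$ blocks none of these paths $P_i$. Hence $S$ is safe. ∎

## 6. Proofs of Theorems 1 and 2

**Proposition 11.** *Let $A$ have mass at most $X$. We can sample a sparse subset containing each task of $A$ with probability $\Omega(1/(\operatorname{llog}X)^2)$. If all tasks of $A$ lie on one path, the probability is $\Omega(1/\operatorname{llog}X)$.*

*Proof.* We may assume $X\ge16$. Put $G=(C\log X)^2$ and $g_t=G\,X^{2^{-t}}$. The congestion of $A$ is at most $g_0$, and $C\sqrt{g_t}\log X=g_{t+1}$.

Apply Lemma 8 repeatedly to the remainder, $\lceil\log\log X\rceil$ times. This gives $O(\log\log X)$ sparse sets and a remainder of congestion at most $2G$. With probability $1/2$, return one of the sparse sets uniformly at random. Otherwise, apply Lemma 10 to the remainder. The bounds follow because $\log(2G)=O(\log\log X)$. ∎

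Let $U$ be the set of the $\lambda-2$ vertices of degree three. Let $A_1$ be the set of tasks containing a vertex of $U$, and $A_0$ the set of other tasks. Each task of $A_0$ lies in a component of $T-U$, and these components are paths.

Split the cluster $T$, without ports, at $U$. The tasks with home $T$ are exactly those of $A_1$. By Lemma 7, for any solution of the relaxation, the ordinary ones form a sparse set and the special ones have mass $O(\lambda)$. With equal probabilities, return the ordinary tasks or apply Proposition 11 to the special ones. This proves:

$(**)$ *We can sample a sparse set containing each task of $A_1$ with probability $\Omega(1/(\operatorname{llog}\lambda)^2)$.*

**Proof of Theorem 1.** Maximize $\sum_iw_ix_i$ over the relaxation for $A_1$. By Lemma 4, $(**)$ and Lemma 6, we obtain an $O((\operatorname{llog}\lambda)^2)$-approximation for $A_1$. For $A_0$, run the $(7+\varepsilon)$-approximation of [4] on each component of $T-U$ and take the union. Return the better of the two solutions. The optimum is at most the sum of the optima for $A_0$ and $A_1$, so the ratio follows. ∎

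**Proof of Theorem 2.** We can optimize linear functions over the projection of (1)–(4) onto $x$. This projection is down-closed, because scaling down all variables of one task preserves the constraints.

For such a polytope, the continuous greedy algorithm [6] finds, with high probability, a point $x$ for which $\Phi(x)$ is at least $1-1/\mathrm e-o(1)$ times the best value of an integral point. By Lemma 4, $\Phi(x)=\Omega(\mathrm{OPT})$. Extend $x$ to a solution of (1)–(4) by linear programming.

Apply the path case of Proposition 11, with $X=n$, to the tasks in each component of $T-U$. The components share no edges, so the union of the sampled sets is sparse. Choose with equal probability between this union and the set from $(**)$, and apply Lemma 6.

For bag constraints, let $\varphi(S)$ be the sum over all bags of the largest profit of a task of $S$ in that bag, counting zero for unused bags. This function is monotone and submodular. At the end, keep only the best selected task of each bag. ∎

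## 7. No constant-factor approximation

Notation in this section is independent of the preceding sections. We first establish a gap for a budgeted group Steiner problem, with all parameters constant. This adapts Feige's covering gadget [11] and the recursive composition of Halperin and Krauthgamer [16]. We then insert that problem into a recursion modelled on Burling's construction [5] and its weighted version by Walczak [18].

We use the standard hardness of Label Cover, which follows from the PCP theorem and parallel repetition [17]; see [11] for regularity.

> For every $\delta>0$ there is a constant $r$ for which the following problem is NP-hard. The input is a biregular bipartite multigraph with a map $\pi_e:[r]\to[r]$ for each edge. A labelling of the vertices by $[r]$ satisfies $e$ if $\pi_e$ maps the label of its left end to the label of its right end. Distinguish instances in which all edges can be satisfied (YES) from those in which at most a $\delta$ fraction can be satisfied (NO).

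### 7.1 A budgeted group Steiner gap

Let $\kappa$ be the number of left vertices. Construct a set system with one set $(u,a)$ for each left vertex $u$ and label $a$. Its elements are the triples $(e_1,e_2,\chi)$, where $e_1,e_2$ are edges, possibly equal, with a common right end, and $\chi:[r]\to\{1,2\}$. The set $(u,a)$ covers this element if, for some $s\in\{1,2\}$, the left end of $e_s$ is $u$ and $\chi(\pi_{e_s}(a))=s$.

**Lemma 12.** *In the YES case, $\kappa$ sets cover all elements. In the NO case, if $\sigma\kappa$ sets cover a fraction $q$ of the elements, then $q+q^2/4\le\sigma+2\delta$.*

*Proof.* In the YES case, take the sets given by a satisfying labelling.

In the NO case, we may assume $\sigma\le2$, since otherwise the bound is trivial. The chosen sets give each left vertex $u$ a list of $\ell_u$ labels, and the mean of $\ell_u$ is $\sigma$. Choose a uniformly random element, and let $u_1,u_2$ be the left ends of its edges. Put $W=2^{-\ell_{u_1}-\ell_{u_2}}$. Say that there is a *collision* if the images of the two lists under $\pi_{e_1}$ and $\pi_{e_2}$ intersect. Without a collision, the probability over $\chi$ that the element is uncovered is at least $W$.

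Label each left vertex randomly from its list. Independently, label each right vertex by choosing a random incident edge and projecting a random label from the list of its left end. Treat empty lists arbitrarily. Given $e_1,e_2$ with a collision, and given that the right vertex chose $e_2$, the edge $e_1$ is satisfied with probability at least $1/(\ell_{u_1}\ell_{u_2})\ge W$. Hence $\mathbb E[W\,\mathbf 1_{\text{collision}}]\le\delta$.

Given the right vertex, $u_1$ and $u_2$ are independent and identically distributed. Using Jensen's inequality, biregularity, and $2^{-\ell}\ge1-\ell/2$ for integers $\ell\ge0$, we get
$$1-q\ge\mathbb EW-\delta\ge(\mathbb E_u2^{-\ell_u})^2-\delta\ge(1-\sigma/2)^2-\delta.$$
So $q\le p+\delta$, where $p=\sigma-\sigma^2/4\in[0,1]$. We have $p+p^2/4\le\sigma$. The claim follows because $t+t^2/4$ is increasing and 2-Lipschitz on $[0,1]$. ∎

A *group instance* is a rooted tree $D$ with all leaves at depth $H$, nonnegative edge costs summing to one, and a list of sets of leaves called *groups*. An edge set *reaches* a group if it contains a path from the root to a leaf of that group.

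**Lemma 13.** *For every rational $\varepsilon\in(0,1)$, there are constants $H$ and $c\in(0,1]$ for which it is NP-hard to distinguish the following group instances.*

- *YES: some edge set of cost at most $c$ reaches all groups.*
- *NO: every edge set $F$ reaches at most a fraction $\varepsilon+\varepsilon\operatorname{cost}(F)/c$ of the groups.*

*Proof.* Choose an even $H>256/\varepsilon^4$, put $\delta=\varepsilon^2/(8H)$, and take the set system above.

The nodes of $D$ are the sequences of at most $H$ sets, ordered by extension. An edge into depth $t$ costs $\kappa^{-t}/Z$, where $Z=\sum_{t=1}^Hr^t$. There are $(\kappa r)^t$ such edges, so the costs sum to one. Put $c=H/Z$. For each sequence of elements $(y_1,\dots,y_H)$, form the group of leaves $(S_1,\dots,S_H)$ with $y_t\in S_t$ for all $t$.

In the YES case, take all sequences over a cover by $\kappa$ sets. This subtree costs $c$ and reaches all groups.

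In the NO case, we may assume that $F$ is a subtree containing the root and that $\operatorname{cost}(F)\le c/\varepsilon$. We show that it reaches at most an $\varepsilon$ fraction of the groups. Let $N_t$ be $\kappa^{-t}$ times its number of nodes at depth $t$. Then
$$\sum_{t=1}^HN_t\le H/\varepsilon,\qquad\sum_{t=0}^HN_t\le2H/\varepsilon.\tag{5}$$

A node $v$ of $F$ at depth $t$ *serves* $(y_{t+1},\dots,y_H)$ if $F$ contains a leaf $(S_1,\dots,S_H)$ below or equal to $v$ with $y_s\in S_s$ for all $s>t$. Let $q(v)$ be the fraction of such sequences that $v$ serves.

For $t<H$, fix $(y_{t+2},\dots,y_H)$ and apply Lemma 12 to the sets corresponding to the children of $v$ in $F$ that serve it. Averaging over these sequences and using convexity gives
$$q(v)+\frac{q(v)^2}4\le\frac1\kappa\sum_{v'\text{ child of }v\text{ in }F}q(v')+2\delta.$$

Let $M_t=\kappa^{-t}\sum_vq(v)$, summed over the nodes of $F$ at depth $t$. Then $M_t\le N_t$, and $M_0$ is the fraction of groups reached. Suppose $M_0>\varepsilon$. All $N_t$ are then positive, and Cauchy–Schwarz gives
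$$M_{t+1}\ge M_t+\frac{M_t^2}{4N_t}-2\delta N_t.$$
By (5), the negative terms total at most $\varepsilon/2$. So $M_t\ge\varepsilon/2$ for all $t$. For $t\ge H/2$ it follows that
$$N_t\ge M_t\ge\frac{\varepsilon^2}{16}\sum_{s<H/2}\frac1{N_s}\ge\frac{\varepsilon^2}{16}\cdot\frac{(H/2)^2}{2H/\varepsilon}=\frac{\varepsilon^3H}{128}.$$
Thus $\sum_{t=1}^HN_t\ge\varepsilon^3H^2/256>H/\varepsilon$, contradicting (5). ∎

### 7.2 The recursion

A *gadget* is a rooted tree with weighted tasks and a probability distribution $\mu$ on *probes*. Each task is a path with one designated *private* edge; several tasks may have the same private edge. Each probe is a path, possibly trivial, starting at the root.

A set $S$ of tasks is *independent* if no task of $S$ contains the private edge of another. It *closes* a probe if the probe contains the private edge of a task of $S$. Let $\beta(S)$ be the probability that a random probe is closed. We track two properties:

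- $\mathbf Y(v)$: some independent set has weight at least $v$.
- $\mathbf N(a)$: every independent set $S$ satisfies $w(S)\le a+\beta(S)$.

Fix a group instance from Lemma 13. Put $\theta=c/\varepsilon$ and $\rho=c/(1+\theta)\in(0,1)$.

**Lemma 14.** *From a gadget $G$, we can construct in polynomial time a gadget $G''$ such that, for all $a,v\ge0$:*

- *in the YES case, $\mathbf Y(v)$ for $G$ implies $\mathbf Y(v+\rho(1/\varepsilon-v))$ for $G''$;*
- *in the NO case, $\mathbf N(a)$ for $G$ implies $\mathbf N(a+\rho)$ for $G''$.*

*Proof.* **Step 1: replace the edges of $D$ by copies of $G$.** We build a gadget $G'$. For each node $y$ of $D$ at depth $t$ and each sequence of probes $p_1,\dots,p_t$ of $G$, we define a vertex $\langle y;p_1,\dots,p_t\rangle$. For $t=0$, it is the root of $G'$.

For each edge $e=yy'$ of $D$ into depth $t$ and each sequence $p_1,\dots,p_{t-1}$, take a fresh copy $G(e;p_1,\dots,p_{t-1})$ of $G$. Identify its root with $\langle y;p_1,\dots,p_{t-1}\rangle$. The end of probe $p_t$ in this copy is $\langle y';p_1,\dots,p_t\rangle$. Multiply the task weights in this copy by
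$$\operatorname{cost}(e)\,\mu(p_1)\cdots\mu(p_{t-1}).$$
These multipliers sum to one over all copies.

For each group $\gamma$ and each $\mathbf p=(p_1,\dots,p_H)$, attach a new pendant edge at the root. For each $y\in\gamma$, add a task from the free end of this edge to $\langle y;\mathbf p\rangle$. Its private edge is the pendant edge. Its weight is $\theta\Pr[\gamma,\mathbf p]$, where $\gamma$ is uniform and the $p_t$ are independent samples from $\mu$.

A random probe of $G'$ is chosen as follows.

- With probability $\theta/(1+\theta)$, take the pendant edge of a random $(\gamma,\mathbf p)$.
- Otherwise, choose a copy of $G$ according to the multipliers, choose one of its probes according to $\mu$, and extend that probe to the root of $G'$.

In the YES case, let $F$ reach all groups at cost at most $c$. In every copy belonging to an edge outside $F$, take the independent set given by $\mathbf Y(v)$. Take nothing in the other copies. For each $(\gamma,\mathbf p)$, take one new task whose leaf $y$ is connected to the root by $F$. These new tasks pass only through unused copies. So $G'$ satisfies $\mathbf Y(\theta+(1-c)v)$.

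In the NO case, let $S$ be independent in $G'$. Let $q$ be the probability that $S$ contains a task of a random $(\gamma,\mathbf p)$; it contains at most one. For each copy of $G$, consider the probability that its own tasks in $S$ close its random probe. Let $\bar\beta$ be the average of these probabilities, weighted by the multipliers. Then
$$w(S)\le\theta q+a+\bar\beta,\qquad\beta(S)\ge\frac{\theta q+\bar\beta}{1+\theta}.$$

Define an edge set $F(\mathbf p)$ of $D$ as follows. It contains an edge $e$ into depth $t$ if the tasks of $S$ in $G(e;p_1,\dots,p_{t-1})$ do not close $p_t$. The expected cost of $F(\mathbf p)$ is $1-\bar\beta$. If $S$ contains a task of $(\gamma,\mathbf p)$, independence implies that $F(\mathbf p)$ reaches $\gamma$. Hence $q\le\varepsilon+\varepsilon(1-\bar\beta)/c$, that is, $\theta q\le c+1-\bar\beta$.

Every independent set of $G'$ therefore satisfies both
$$w(S)\le a+c+1\qquad\text{and}\qquad w(S)\le a+(1+\theta)\beta(S).\tag{6}$$

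**Step 2: restore the coefficient of $\beta$.** Take one copy of $G$, with weights multiplied by $\theta/(1+\theta)$. At the end of each of its probes $p$, attach a fresh copy of $G'$, with weights multiplied by $\mu(p)/(1+\theta)$. This is $G''$. Its random probe is a random probe $p$ of the upper copy, followed by a random probe of the copy of $G'$ attached for $p$.

The copies are edge-disjoint. In the YES case, their independent sets combine to give weight at least
$$\frac{\theta v+\theta+(1-c)v}{1+\theta}=v+\rho(1/\varepsilon-v).$$

In the NO case, let $S$ be independent. Let $\beta_0$ be its closing probability in the upper copy, and $\beta_p$ its closing probability in the copy attached for $p$. Then
$$\beta(S)=\beta_0+\sum_{p\text{ not closed}}\mu(p)\beta_p.$$
Use the first bound of (6) below closed probes and the second below the others:
$$\begin{aligned}(1+\theta)w(S)&\le\theta(a+\beta_0)+\beta_0(a+c+1)+\sum_{p\text{ not closed}}\mu(p)\bigl(a+(1+\theta)\beta_p\bigr)\\&\le(1+\theta)\bigl(a+\beta(S)\bigr)+c.\end{aligned}$$
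This is $\mathbf N(a+\rho)$. Both steps take polynomial time because $H$ is constant. ∎

### 7.3 Proof of Theorem 3

Start with the gadget consisting of one vertex, no tasks and the trivial probe. It satisfies $\mathbf Y(0)$ and $\mathbf N(0)$. Apply Lemma 14 for $k=\lceil1/\rho\rceil$ rounds. Since $k$ is constant, this takes polynomial time. The maximum weight of an independent set is then

- at least $(1-(1-\rho)^k)/\varepsilon\ge1/(2\varepsilon)$ in the YES case;
- at most $k\rho+1\le3$ in the NO case.

It remains to express independence by capacities. Give *rank* $s$ to the new pendant edges and new tasks of round $s$, and let copies inherit ranks. Every edge has a rank. The path of a rank-$s$ task consists of its private edge, of rank $s$, and edges of smaller rank.

Let $n$ be the final number of tasks. Give each rank-$s$ edge capacity $n^{k-s}$, and each rank-$s$ task demand $n^{k-s}$. Use the weights as profits, clearing denominators.

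Every task fills its private edge, so feasible sets are independent. Conversely, let $S$ be independent and let $e$ have rank $s$. If $e$ is private for a task of $S$, no other task of $S$ uses it. Otherwise, every task of $S$ on $e$ has rank above $s$, so their total demand is at most $n\cdot n^{k-s-1}=u_e$. Thus the feasible sets are exactly the independent sets.

The gap is at least $1/(6\varepsilon)$, and $\varepsilon$ was arbitrary. All demands and capacities are at most $n^k$. ∎

The approximability of unsplittable flow on trees thus lies between superconstant and $O((\log\log n)^2)$. Its exact order remains open.
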